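\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,times,bm,enumitem}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cplx}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\oo}{{\mathfrak o}}
\newcommand{\bpi}{\bm{\pi}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{{\bf Universal triviality of $CH_0$ and \\ $\aone$-connectedness of complete intersections}}
\author{Claude}
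\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth Fano complete intersections in projective space that have universally trivial $CH_0$, and so are stably $\aone$-connected, but that are not $\aone$-connected. In particular, a decomposition of the diagonal does not force a smooth complete intersection to be stably rational, or even retract rational. The examples include intersections of two quintics in every dimension $\geq 65$. They can be defined over $\Q$, and they exist in positive characteristic as well. The obstruction is a set of points on a singular degeneration that no rational curve can leave.
\end{abstract}

\section{Introduction}
Let $X$ be a smooth projective variety over an algebraically closed field $k$. There are implications
\begin{center}
\{stably rational\} $\Rightarrow$ \{retract rational\} $\Rightarrow$ \{$\aone$-connected\} $\Rightarrow$ \{stably $\aone$-connected\}.
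\end{center}
The last two conditions come from $\aone$-homotopy theory, but each has a classical meaning. By Asok and Morel \cite{AM}, $X$ is $\aone$-connected exactly when, over every extension of $k$, any two rational points are joined by a chain of rational curves. By Asok \cite{Asok}, $X$ is stably $\aone$-connected exactly when $CH_0$ is universally trivial, that is, when the diagonal of $X$ admits an integral Chow-theoretic decomposition.

Asok asked whether homotopy theory supplies obstructions to stable rationality that go beyond $CH_0$. He showed that the last implication is strict, using surfaces of general type. Rationally connected examples were found only recently. Fiammengo and L\"uders \cite{FL}, answering questions from \cite{HS} and \cite{Schreieder}, give a conic bundle over $\PP^3$ and a sevenfold with unirational parametrizations of coprime degrees; they also report an independent example of Ottem. The first implication is strict as well, by Gong, Liang and Xu \cite{GLX}, whose example is fibered in tori.

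These varieties were built for the purpose, and they leave open what happens in the class for which the decomposition of the diagonal is most often used: smooth complete intersections in projective space. In that class the obstruction has been very successful. Starting from \cite{Voisin,CTP}, it is now known to apply to very general cubic threefolds \cite{EGFS} and to very general hypersurfaces of every degree $\geq 4$ \cite{Hotchkiss,BBPZ}. On the other hand, it vanishes for some special hypersurfaces, such as Fermat hypersurfaces of prime degree and large dimension \cite[Theorem 1.7]{FL}. Must a smooth complete intersection with a decomposition of the diagonal be stably rational, or at least $\aone$-connected? We show that the answer is no.

\begin{thmintro}[See Section~\ref{ss:main}]
\label{thmintro:main}
Let $k$ be an algebraically closed field that is not algebraic over a finite field, and let $d \geq 5$. Assume that either
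\begin{enumerate}[noitemsep,topsep=1pt]
\item $r = 2$, $d$ is a prime invertible in $k$, and $N = 12d+3$ or $N \geq 12d+5$; or
\item $r = 3$, $d(d-1)$ is invertible in $k$, and $N \geq 39d$.
\end{enumerate}
Then there is a smooth complete intersection $X \subset \PP^{N+r}_k$ of $r$ hypersurfaces of degree $d$ that is stably $\aone$-connected but not $\aone$-connected. More precisely, $CH_0(X_L) = \Z$ for every extension $L/k$, while $X(L)$ has infinitely many $R$-equivalence classes for some $L$. If $k$ has characteristic $0$, then $X$ can be defined over $\Q$.
\end{thmintro}

These are Fano varieties of Picard number one. We know of no earlier example of a complete intersection, or of a Fano variety of Picard number one, over an algebraically closed field, that has a decomposition of the diagonal and is not stably rational. The equations are easy to describe. For instance, if $u_0,\ldots,u_{10}$ are disjoint sets of six variables, and $f_j,g_j$ are very general complex quintic forms, then one may take
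\[
X = \{\, f_0(u_0) + \cdots + f_{10}(u_{10}) = g_0(u_0) + \cdots + g_{10}(u_{10}) = 0 \,\} \subset \PP^{65}.
\]
Stable connectedness holds for every smooth variety of this shape.

\begin{thmintro}[See Theorem~\ref{thm:stable}]
\label{thmintro:stable}
Let $d$ be a prime invertible in the algebraically closed field $k$. Divide the variables into $rd+1$ blocks of size at least $r+1$. If a smooth complete intersection is cut out by $r$ forms of degree $d$, each of which is a sum of forms in the separate blocks, then it has universally trivial $CH_0$.
\end{thmintro}

The proof of Theorem~\ref{thmintro:stable} combines two known ideas. The first is the group-ring method of Inose and Mizukami \cite{IM}, which was applied to universal triviality of $CH_0$ in \cite{FL}. The second is Roitman's use of lines \cite{Roitman}; see also \cite{CL}. For cubic hypersurfaces with separated variables there is earlier work of Colliot-Th\'el\`ene \cite{CTdiagonal}.

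To disprove $\aone$-connectedness we specialize $R$-equivalence, as in \cite{CTsurvey,HS,FL}. The new ingredient is the obstruction on the special fiber, which uses neither differential forms nor cohomology, and needs no resolution of singularities. The special fiber is cut out by two equations $A = G = 0$. We start from a point whose $j$-th block of coordinates lies over the generic point of a variety $Z_j$ with nef canonical class. The equation $A = 0$ prevents any block from becoming small compared to the others. As long as this is so, the equation $G = 0$ prevents any block from leaving $Z_j$. Finally, no rational curve can move a block within $Z_j$. The first constraint comes from anisotropic forms of degree $d$, and the second from an anisotropic quadratic form; for odd $d$ these degrees are coprime, which is why zero-cycles need not detect them.

We do not obtain examples among hypersurfaces, and we do not address the middle implication above; see Remark~\ref{rem:open}.

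\subsubsection*{Notation/Conventions}
The letters $k$ and $\kappa$ denote algebraically closed fields. We write $\PP(V)$ for the space of lines in $V$. A {\em system} $f = (f^1,\ldots,f^r)$ is an $r$-tuple of forms of one degree $d \geq 2$ on $V$, and $X_f \subset \PP(V)$ is its zero scheme. We call $f$ {\em nonsingular} if its Jacobian matrix has rank $r$ at every point of $X_f$. Valuations are written additively.

\section{Complete intersections with separated variables}
Section~\ref{ss:recollections} states the results we quote and introduces two families of complete intersections. Section~\ref{ss:stable} proves that their members are stably $\aone$-connected. Section~\ref{ss:special} studies $R$-equivalence on one singular member; its outcome is Proposition~\ref{prop:trap}. Section~\ref{ss:main} passes to nearby smooth members and proves Theorem~\ref{thmintro:main}.

\subsection{Connectedness and $R$-equivalence}
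\label{ss:recollections}
If $Y$ is a projective scheme over a field $K$, then $R$-equivalence on $Y(K)$ is generated by the relations $\varphi(0) \sim \varphi(1)$, where $\varphi\colon \pone_K \to Y$ is a $K$-morphism. If $X$ is a smooth connected projective $k$-variety with function field $E$, we write $\delta \in X(E)$ for the generic point and $\xi_X$ for its class in
\[
Q(X) := \operatorname{coker}\bigl(CH_0(X) \to CH_0(X_E)\bigr).
\]

\begin{thm}
\label{thm:recall}
Let $X$ be a smooth connected projective $k$-variety.
\begin{enumerate}[noitemsep,topsep=1pt]
\item If $\xi_X = 0$, then the degree map $CH_0(X_L) \to \Z$ is bijective for every extension $L/k$ \cite[Lemma 1.3]{ACTP}. In that case $X$ is stably $\aone$-connected \cite[Lemma 2.1.3 and Theorem 2.2.1]{Asok}.
\item If $X$ is $\aone$-connected, then $X(L)/R$ is a point for every extension $L/k$ \cite[Theorem 2.4.3]{AM}. The same holds if $X$ is retract rational; see \cite[Lemmas 2.13 and 2.16]{FL}.
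\item Let $O$ be a discrete valuation ring with fraction field $F$ and residue field $K$, and let $\mathcal X$ be any projective $O$-scheme. Reduction of points induces a map $\mathcal X(F)/R \to \mathcal X(K)/R$ \cite[Proposition 3.1]{Madore}; see also \cite{Kollar} and \cite[Lemma 2.8]{FL}.
\end{enumerate}
\end{thm}

The result quoted from \cite{AM} concerns finitely generated separable extensions. This suffices, since $k$ is perfect and any two points are defined over a finitely generated extension.

\begin{defn}
\label{defn:split}
Fix $r \geq 1$ and $d \geq 2$, and put $J = rd$ and $I = r(d-1)$. Let $V = V_0 \oplus \cdots \oplus V_J$, where $\dim V_j = n_j \geq 1$, and write $u_j$ for the coordinate vector on $V_j$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item A {\em split system} is a system $f = \sum_{j=0}^J f_j(u_j)$ on $V$, where each $f_j$ is an $r$-tuple of forms of degree $d$ on $V_j$.
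\item An {\em augmented system} is a system $f = \sum_{j=0}^J f_j(u_j) + \sum_{i=1}^I \lambda_i(u_0)z_i^{d-1}$ on $V \oplus k^I$, where the $f_j$ are as before, $z_1,\ldots,z_I$ are the coordinates on $k^I$, and each $\lambda_i$ is an $r$-tuple of linear forms on $V_0$.
\end{enumerate}
\end{defn}

The systems of either type form an affine space, and the definition makes sense over any ring. An augmented system is also split, with $V_0 \oplus k^I$ in place of $V_0$. Augmented systems are needed only when $d$ is not prime.

\subsection{Stable $\aone$-connectedness}
\label{ss:stable}
We will annihilate $\xi_X$ by two coprime integers.

\begin{lem}
\label{lem:norms}
Let $e \geq 2$ be invertible in $k$, and let $W,U_1,\ldots,U_{re}$ be nonzero vector spaces. Let
\[
f = g_0(w) + \sum_{j=1}^{re} g_j(w,u_j)
\]
be a nonsingular system on $W \oplus U_1 \oplus \cdots \oplus U_{re}$, where $g_j$ is homogeneous of degree $e$ in $u_j$. Assume that any $r$ of the $r$-tuples $g_0,\ldots,g_{re}$ are linearly independent over the field of rational functions. Then $\xi_{X_f}$ is killed by a power of $e$.
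\end{lem}

\begin{proof}
The smooth complete intersection $X = X_f$ has positive dimension, so it is connected. The group $\Delta = \mu_e^{re}$ acts on $X$ by scaling the spaces $U_j$, and hence acts on $Q(X)$.

Let $S_1,\ldots,S_r$ be disjoint nonempty subsets of $\{1,\ldots,re\}$, and let $S_0$ be the complement of their union in $\{0,\ldots,re\}$. Let $\Delta_S \cong \mu_e^r$ be the subgroup whose $i$-th factor scales $U_{S_i} = \bigoplus_{j \in S_i} U_j$, and let $N_S \in \Z[\Delta]$ be the sum of its elements. We claim that $N_S\,\xi_X = 0$.

Put $U_{S_0} = W \oplus \bigoplus_{0 \neq j \in S_0} U_j$ and $g_{S_i} = \sum_{j \in S_i} g_j$. All maximal minors of the $r \times (r+1)$ matrix $(g_{S_0},\ldots,g_{S_r})$ are nonzero. Indeed, this reduces to the hypothesis if we keep one $u_j$ from each of $S_1,\ldots,S_r$ and set the others equal to zero. Let $B^\circ$ be the dense open subset of $B = \prod_{i=0}^r \PP(U_{S_i})$ where no such minor vanishes, and let $X^\circ \subset X$ be its preimage under the linear projections. The fiber of $X^\circ$ over $([v_0],\ldots,[v_r]) \in B^\circ$ consists of the points $[v_0 : c_1v_1 : \cdots : c_rv_r]$ with
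\[
g_{S_0}(v) + c_1^e g_{S_1}(v) + \cdots + c_r^e g_{S_r}(v) = 0.
\]
By Cramer's rule, these equations prescribe a nonzero value for each $c_i^e$. Thus the projection $p\colon X^\circ \to B^\circ$ is a $\Delta_S$-torsor. The closure of its graph is a correspondence from $B$ to $X$, defined over $k$. It coincides with $X^\circ$ over $B^\circ$, and so it sends $p(\delta) \in B(E)$ to $N_S\,\delta$. Since $B$ is a product of projective spaces, $p(\delta)$ is rationally equivalent to a $k$-point. The claim follows.

It remains to see that the elements $N_S$ generate the unit ideal of $\Z[1/e][\Delta]$. Let $\chi$ be a homomorphism from this ring to a field. Fix a generator of $\mu_e$, and let $\chi_j$ be the value of $\chi$ on that generator placed in the $j$-th factor. The $\chi_j$ lie in a group of order at most $e$. By comparing partial products, any $e$ of them contain a nonempty subfamily with product $1$. Dividing $\{1,\ldots,re\}$ into $r$ groups of size $e$, we find $S_1,\ldots,S_r$ such that $\chi$ is trivial on $\Delta_S$. Then $\chi(N_S) = e^r \neq 0$. Hence no maximal ideal contains all the $N_S$.
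\end{proof}

\begin{lem}
\label{lem:dpower}
If $d$ is invertible in $k$ and $f$ is a nonsingular split system, then $\xi_{X_f}$ is killed by a power of $d$.
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem:norms} with $e = d$, $W = V_0$ and $U_j = V_j$; only the independence hypothesis needs proof. If it fails, choose a minimal dependent family $(f_j)_{j \in S}$ with $|S| \leq r$. For general $(u_j)_{j \in S}$ there is a relation $\sum_{j \in S} b_jf_j(u_j) = 0$ with every $b_j \neq 0$, and then $(b_j^{1/d}u_j)_{j \in S}$ is a zero of $f$. Writing $V_S = \bigoplus_{j \in S} V_j$, we conclude that $X_f \cap \PP(V_S)$ dominates $\prod_{j \in S} \PP(V_j)$. It therefore has a component of codimension at most $|S|-1 < r$ in $\PP(V_S)$. But the partial derivatives of $f$ in the other blocks vanish on $V_S$, so $f|_{V_S}$ is nonsingular. This is a contradiction.
\end{proof}

\begin{lem}
\label{lem:lines}
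If $d$ is prime, all $n_j \geq r+1$, and $f$ is a nonsingular split system, then $\xi_{X_f}$ is killed by an integer prime to $d$.
\end{lem}

\begin{proof}
Each $f_j$ has a nonzero zero in $V_j$. These zeros span a subspace $\Lambda \subset V$ of dimension $rd+1$ on which $f$ vanishes. Let $u \in V \otimes E$ represent $\delta$. For $\lambda \in \Lambda \otimes E$, we have
\[
f(u + \lambda) = \sum_{i=1}^{d-1} \phi_i(\lambda),
\]
where $\phi_i$ is an $r$-tuple of forms of degree $i$. These $r(d-1)$ forms, together with $r$ linear forms, cut out a subscheme of $\PP(\Lambda)_E = \PP^{rd}_E$. Their refined intersection \cite[\S 14.1]{Fulton} is a zero-cycle class on this subscheme of degree $((d-1)!)^r$. Hence the $\phi_i$ have a common zero $\lambda \neq 0$ over a finite extension $E'/E$ of degree prime to $d$.

The line through $\delta$ and $[\lambda]$ lies in $X_f$, and $[\lambda]$ is rationally equivalent to a $k$-point inside $\PP(\Lambda)_{E'}$. Pushing forward from $E'$ to $E$ gives $[E':E]\,\xi_{X_f} = 0$.
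\end{proof}

\begin{thm}
\label{thm:stable}
In each of the following cases, $X_f$ is a smooth complete intersection with universally trivial $CH_0$, and so is stably $\aone$-connected.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The degree $d$ is a prime invertible in $k$, all $n_j \geq r+1$, and $f$ is any nonsingular split system.
\item We have $d \geq 3$, $d(d-1)$ is invertible in $k$, $n_0 \geq I+r-1$, and $f$ lies in a suitable dense open subset of the space of augmented systems.
\end{enumerate}
In the first case, the nonsingular systems form a dense open subset of the space of split systems.
\end{thm}

\begin{proof}
Point (1) follows from Lemmas~\ref{lem:dpower} and \ref{lem:lines} and Theorem~\ref{thm:recall}(1). For the last assertion, note that nonsingularity is an open condition. It holds for a diagonal system whose coefficient matrix has no vanishing $r \times r$ minor.

For Point (2), we first check that a general augmented system is nonsingular. We do so separately on each orbit $\Theta$ of the coordinate torus.

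Suppose that $z = 0$ or $u_0 \neq 0$ on $\Theta$. Choose a coordinate $y_0$ of $V$ that does not vanish on $\Theta$, taking it from $V_0$ if $u_0 \neq 0$. Let $y$ run through the other nonvanishing coordinates of $V$, and $z_i$ through the nonvanishing coordinates of $k^I$. The functions $y^d/y_0^d$ and $y_0z_i^{d-1}/y_0^d$ are \'etale coordinates on $\Theta$. The forms allowed in an augmented system therefore define an unramified morphism from $\Theta$ to a projective space. By Bertini's theorem for unramified morphisms \cite[\S 6]{Jouanolou}, a general $f$ has Jacobian of rank $r$ along $X_f \cap \Theta$.

On the other orbits we have $u_0 = 0$ and $z \neq 0$. There the derivative of $f$ in the $V_0$-directions is the $r$-tuple of linear forms $\sum_i z_i^{d-1}\lambda_i$. The condition that this have rank $r$ for every $z \neq 0$ is open. It holds for $\lambda_i = (y_i,y_{i+1},\ldots,y_{i+r-1})$, where $y_1,\ldots,y_{n_0}$ are the coordinates on $V_0$, because multiplication by a nonzero polynomial in one variable is injective.

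Thus a general $f$ is nonsingular, and Lemma~\ref{lem:dpower} shows that a power of $d$ kills $\xi_{X_f}$. Now apply Lemma~\ref{lem:norms} with $e = d-1$, $W = V$, $g_0 = \sum_j f_j$ and $g_i = \lambda_iz_i^{d-1}$. Independence of any given $r$ of the $g_i$ is an open condition. It is nonempty, since we may take them to be monomial multiples of the standard basis vectors. So for general $f$ a power of $d-1$ also kills $\xi_{X_f}$, whence $\xi_{X_f} = 0$.
\end{proof}

\subsection{$R$-equivalence on a singular intersection}
\label{ss:special}
In this section $d \geq 5$ is invertible in $\kappa$. We call an integer $n$ {\em admissible} if $n \geq 10$, or if $d$ is odd and $n \in \{6,8,9\}$. For such $n$ put $s = \lceil n/2 \rceil$ and $m = n-1-s$. Then $m \geq 2$ and $s \leq \binom{m+1}{2}$, and moreover $s \leq \binom{m}{2}$ if $n \geq 10$.

\begin{lem}
\label{lem:quadrics}
Let $n$ be admissible. Over any infinite field, there is a smooth complete intersection $Z = \{q_1 = \cdots = q_s = 0\}$ of quadrics in $\PP^{n-1}$, with coordinates $x_0,\ldots,x_m,y_1,\ldots,y_s$, such that
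\begin{enumerate}[noitemsep,topsep=1pt]
\item $Z$ contains $o = [1:0:\cdots:0]$, and the functions $\tau_i = x_i/x_0$, $1 \leq i \leq m$, are local parameters at $o$;
\item the expansions of $y_1/x_0,\ldots,y_s/x_0$ as power series in the $\tau_i$ have no terms of degree $< 2$, and their quadratic parts are linearly independent.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the affine space of $s$-tuples of quadrics through $o$. Nonsingularity is a nonempty open condition on it. So is the condition of being nonsingular at $o$ with a second fundamental form that spans an $s$-dimensional space of quadrics. Indeed, this holds for $q_l = x_0y_l - \mu_l$, where the $\mu_l$ are distinct quadratic monomials in $x_1,\ldots,x_m$. Choose a tuple satisfying both conditions, and choose coordinates in which the tangent space at $o$ is $\{y = 0\}$.
\end{proof}

Assume that $n_0,\ldots,n_J$ are admissible. For each $j$ choose $Z_j \subset \PP(V_j)$ over $\kappa$ as in Lemma~\ref{lem:quadrics}, and add an index $j$ to the accompanying notation. Let
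\[
K_0 = \kappa(a_1,\ldots,a_J), \qquad a_0 = -(a_1 + \cdots + a_J),
\]
where $a_1,\ldots,a_J$ are independent variables. Choose real numbers $e_{ji}$, for $0 \leq j \leq J$ and $1 \leq i \leq m_j$, that are linearly independent over $\Q$ and satisfy
\begin{equation}
\label{eq:weights}
2 < d\,e_{j1} < 3, \qquad 2 < e_{ji} < 3 \quad (i \geq 2).
\end{equation}
Put $\Gamma_j = \bigoplus_i \Z e_{ji}$ and $\Gamma = \bigoplus_j \Gamma_j \subset \mathbb R$. Let $K = K_0((t^\Gamma))$ be the field of Hahn series. It is complete for its valuation $\nu$, with value group $\Gamma$ and residue field $K_0$.

For $\alpha \in \kappa^\times$, substitute
\[
\tau_{j1} = a_jt^{de_{j1}}, \qquad \tau_{j2} = \alpha t^{e_{j2}}, \qquad \tau_{ji} = t^{e_{ji}} \quad (i \geq 3)
\]
into the power series of Lemma~\ref{lem:quadrics}. This gives a point of $Z_j(K)$. We represent it by the vector $u_j^\alpha \in V_j \otimes K$ whose coordinate $x_{j0}$ equals $t^{-e_{j1}}$. With this normalization,
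\begin{equation}
\label{eq:value}
(x_{j0}^{d-1}x_{j1})(u_j^\alpha) = a_j.
\end{equation}

\begin{lem}
\label{lem:rigid}
Every $K$-morphism $\psi\colon \pone_K \to (Z_j)_K$ with $\psi(0) = [u_j^\alpha]$ is constant.
\end{lem}

\begin{proof}
Let $\partial_i$ be the $K_0$-derivation of $K$ that acts termwise, multiplying $t^\gamma$ by the coefficient of $e_{ji}$ in $\gamma$. It extends to a $\kappa$-derivation of the structure sheaf of $\pone_K$ that kills the standard coordinate, and so gives a global section of $\psi^*T_{Z_j}$. The $\tau_{ji}$ are \'etale coordinates at $\psi(0)$, and the matrix $(\partial_i\tau_{ji'})$ at that point is diagonal with nonzero entries. We obtain a map $\OO^{m_j} \to \psi^*T_{Z_j}$ that is an isomorphism at $0$.

The canonical bundle $\OO(2s_j-n_j)$ of $Z_j$ is nef, so $\psi^*T_{Z_j}$ has degree $\leq 0$. The determinant of our map therefore vanishes nowhere, and $\psi^*T_{Z_j}$ is trivial. It follows that $d\psi\colon \OO(2) \to \psi^*T_{Z_j}$ is zero. In characteristic $0$ we are done. In characteristic $p$, the map $\psi$ factors through the $p$-th power map of $\pone_K$, which fixes $0$, and we conclude by induction on the degree.
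\end{proof}

\begin{lem}
\label{lem:coefficients}
There are forms $h_{j1},\ldots,h_{js_j}$ of degree $d-4$ on $V_j$ such that, for every $\alpha$, the classes of the $\nu(h_{jl}(u_j^\alpha))$ in $\Gamma_j/2\Gamma_j$ are distinct and nonzero. They can be defined over any subfield of $\kappa$ over which the $q_{jl}$ are defined.
\end{lem}

\begin{proof}
We drop the index $j$. Suppose $d$ is even, so that $d \geq 6$ and $n \geq 10$. For $i < i'$ in $\{0,2,3,\ldots,m\}$, the form $x_0^{d-6}x_ix_{i'}$ gives the class $e_i + e_{i'}$, where $e_0 := 0$. These $\binom m2 \geq s$ classes are distinct and nonzero.

Suppose $d$ is odd. We use forms $x_0^{d-5}\ell$ with $\ell$ linear. Such a form gives the class $e_1 + \nu(\ell/x_0)$, and $\nu(\tau_i) \equiv e_i$ modulo $2$ for every $i$. Distinct monomials in the $\tau_i$ have distinct valuations. By \eqref{eq:weights}, quadratic monomials have smaller valuation than monomials of higher degree. Gaussian elimination and Lemma~\ref{lem:quadrics}(2) thus give $s$ linear combinations $\ell$ of the $y_l$ such that the series $\ell/x_0$ have distinct quadratic leading monomials. At most $m$ of these monomials are squares, so at least $s-m$ have the form $\tau_i\tau_{i'}$ with $i \neq i'$. Take $s-m$ such forms $\ell$, together with $x_0,x_2,\ldots,x_m$. The resulting $s$ classes $\nu(\ell/x_0)$ are distinct and different from $e_1$, as required.
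\end{proof}

Now consider the following forms of degree $d$, each of which is a sum of forms in the separate blocks:
\begin{equation}
\label{eq:AG}
A = \sum_{j=0}^J x_{j0}^{d-1}x_{j1}, \qquad G = \sum_{j=0}^J \sum_{l=1}^{s_j} h_{jl}\,q_{jl}^2.
\end{equation}
In the split case we set $Y = \{A = G = 0\} \subset \PP(V)$. In the augmented case we assume that $n_0 \geq 2I+4$, so that $m_0 \geq I+1$, and we set
\[
H = \sum_{i=1}^I x_{0,i+1}\,z_i^{d-1}, \qquad Y = \{A = G = H = 0\} \subset \PP(V \oplus \kappa^I).
\]
In both cases define a subset of $\PP(V)(K)$ by
\[
\Omega_\alpha = \Bigl\{\, [\gamma_0u_0^\alpha : \cdots : \gamma_Ju_J^\alpha] \;:\; 0 \neq \gamma \in K^{J+1},\ \textstyle\sum_j a_j\gamma_j^d = 0 \,\Bigr\}.
\]
By \eqref{eq:value}, it is contained in $Y(K)$. It contains $[u^\alpha] = [u_0^\alpha : \cdots : u_J^\alpha]$, because $\sum_j a_j = 0$.

\begin{prop}
\label{prop:trap}
The sets $\Omega_\alpha$, $\alpha \in \kappa^\times$, are pairwise disjoint, and each is a union of $R$-equivalence classes of $Y(K)$.
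\end{prop}

\begin{proof}
We use Springer's familiar observation. If $b_1,\ldots,b_M$ are nonzero elements of a valued field whose valuations are distinct modulo $e$ times the value group, then $\sum b_iX_i^e$ has no nontrivial zero, since its nonzero terms have distinct valuations. Looking at terms of lowest order in $T$, we deduce:
\begin{itemize}[topsep=2pt]
\item[$(*)$] if $b_i(T)$ and $X_i(T)$ are polynomials with $b_i(0) = b_i$ and $\sum b_i(T)X_i(T)^e = 0$, then all $X_i(T)$ vanish.
\end{itemize}

{\em Step 1: if $0 \neq \gamma \in K^{J+1}$ satisfies $\sum a_j\gamma_j^d = 0$, then all $\gamma_j$ have the same valuation.} Scale $\gamma$ so that $\min_j \nu(\gamma_j) = 0$. Reduction gives a nontrivial solution of $\sum a_j\bar\gamma_j^d = 0$ in $K_0$. Suppose $\bar\gamma_i = 0$ for some $i$. The field $K_0$ is purely transcendental over $\kappa$ on the $a_j$ with $j \neq i$. Applying the observation to a lexicographic monomial valuation in these variables, we find that $\sum_{j \neq i} a_jX_j^d$ has no nontrivial zero over $K_0$. This is a contradiction, so every $\gamma_j$ is a unit.

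In particular no $\gamma_j$ is zero. A point of $\Omega_\alpha$ therefore determines $[u_0^\alpha]$, and hence $\alpha$. This proves disjointness.

Now let $\varphi\colon \pone_K \to Y_K$ be a morphism with $\varphi(0) \in \Omega_\alpha$. We must show that $\varphi(1) \in \Omega_\alpha$. Represent $\varphi$ by polynomials in $T$ without common zero, grouped into vectors $v_j(T) \in V_j \otimes K[T]$ and, in the augmented case, $z_i(T) \in K[T]$. By Step 1 we may scale them so that $v_j(0) = \gamma_ju_j^\alpha$ with $\nu(\gamma_j) = 0$ for all $j$.

{\em Step 2: all $q_{jl}(v_j(T))$ and all $z_i(T)$ vanish.} The equation $G = 0$ reads
\[
\sum_{j,l} h_{jl}(v_j(T))\,q_{jl}(v_j(T))^2 = 0.
\]
Since $\gamma_j$ is a unit, $h_{jl}(v_j(0))$ has the same valuation as $h_{jl}(u_j^\alpha)$. By Lemma~\ref{lem:coefficients}, these valuations are distinct modulo $2\Gamma$ for fixed $j$. For different $j$ they are nonzero elements of different summands of $\Gamma/2\Gamma$, so they are again distinct. By $(*)$, we get $q_{jl}(v_j(T)) = 0$. In the augmented case, the coefficients $x_{0,i+1}(v_0(0))$ of $H$ have valuations $e_{0,i+1} - e_{01}$. These are distinct modulo $(d-1)\Gamma$, so $(*)$ gives $z_i(T) = 0$.

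{\em Step 3: conclusion.} Since $v_j(0) \neq 0$, Step 2 shows that $v_j$ defines a morphism $\pone_K \to (Z_j)_K$ sending $0$ to $[u_j^\alpha]$. It is constant by Lemma~\ref{lem:rigid}. Thus $v_j(T) = \gamma_j(T)u_j^\alpha$ for polynomials $\gamma_j(T)$ without common zero. The equation $A = 0$ becomes $\sum a_j\gamma_j(T)^d = 0$. Setting $T = 1$, we find $\varphi(1) \in \Omega_\alpha$.
\end{proof}

\subsection{Failure of $\aone$-connectedness}
\label{ss:main}
The points $[u^\alpha]$ are singular on $Y$, so they need not lift to an arbitrary smoothing. We choose the direction of the smoothing so that they do.

Let $\oo$ be an excellent henselian discrete valuation ring with uniformizer $\pi$, residue field $\kappa$ and fraction field $k_0$. Keep the hypotheses of Section~\ref{ss:special}. Assume $r \geq 2$ in the split case and $r \geq 3$ in the augmented case. Lift the forms $q_{jl}$ and $h_{jl}$ to $\oo$, and define $A$, $G$ and $H$ over $\oo$ by the same formulas as before; in the split case put $H = 0$. For $2 \leq i \leq r$ let $B_i = x_{i0}^{d-2}q_{i1}$, a form in the $i$-th block. Define a split (respectively, augmented) system over $\oo$ by taking the first $r$ terms of
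\begin{equation}
\label{eq:fcirc}
f^\circ = (A,\; G + \pi B_2,\; H + \pi B_3,\; \pi B_4,\; \ldots).
\end{equation}

\begin{thm}
\label{thm:unstable}
Let $f$ be a system over $\oo$ with $f \equiv f^\circ$ modulo $\pi^{2r-1}$. For every algebraically closed field $k \supset k_0$, there is an extension $L/k$ such that $X_f(L)/R$ is infinite.
\end{thm}

\begin{proof}
Let $O \supset \oo$ be a complete discrete valuation ring with uniformizer $\pi$ and residue field $K$ \cite[Theorem 29.1]{Matsumura}, and let $F$ be its fraction field. The special fiber of the projective $O$-scheme $X_f$ is $Y_K$.

We first lift the points $[u^\alpha]$. The differentials of the $q_{jl}$ and of $A$ are linearly independent at $u^\alpha$. Indeed, those of the $q_{jl}$ are independent because each $Z_j$ is a smooth complete intersection. Moreover, the Euler vector field of $V_0$ kills them at $u^\alpha$, whereas it sends $A$ to $d \cdot a_0 \neq 0$. By Hensel's lemma, $u^\alpha$ lifts to an $O$-vector $\tilde u$ at which $A$ and all $q_{jl}$ vanish; in the augmented case we take $z = 0$.

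We have $f^\circ(\tilde u) = 0$, and the differentials of $G$ and $H$ vanish at $\tilde u$. The rows of the Jacobian of $f^\circ$ at $\tilde u$ are therefore $dA$ and $\pi x_{i0}^{d-2}\,dq_{i1}$ for $2 \leq i \leq r$. Since $x_{i0}(\tilde u)$ is a unit of $O$, some $r \times r$ minor has $\pi$-adic order exactly $r-1$. The same is then true for $f$, and $f(\tilde u) \equiv 0$ modulo $\pi^{2(r-1)+1}$. By Newton's form of Hensel's lemma, $f$ has a zero congruent to $\tilde u$ modulo $\pi^r$. We obtain points $P_\alpha \in X_f(F)$ that reduce to $[u^\alpha]$.

Next we enlarge the base field. Let $k_1/k_0$ be a finite extension. Since $\oo$ is excellent and henselian and $\kappa$ is algebraically closed, the valuation ring $\oo_1$ of $k_1$ is generated over $\oo$ by a root of an Eisenstein polynomial. That polynomial remains Eisenstein over $O$. Hence $O \otimes_\oo \oo_1$ is a discrete valuation ring with fraction field $F \otimes_{k_0} k_1$ and with the {\em same} residue field $K$. By Theorem~\ref{thm:recall}(3) and Proposition~\ref{prop:trap}, the $P_\alpha$ are pairwise inequivalent over $F \otimes_{k_0} k_1$. Let $\bar k_0$ be the algebraic closure of $k_0$ in $k$. Passing to the union over $k_1$, the $P_\alpha$ are pairwise inequivalent over the field $F' = F \otimes_{k_0} \bar k_0$.

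Finally, let $L$ be the fraction field of the domain $F' \otimes_{\bar k_0} k$. Suppose $P_\alpha$ and $P_\beta$ are $R$-equivalent over $L$. Then they are $R$-equivalent over $F'(S)$ for some $\bar k_0$-variety $S$. Local parameters at a smooth $\bar k_0$-point of $S$ give a chain of discrete valuations leading from $F'(S)$ to $F'$. Applying Theorem~\ref{thm:recall}(3) along this chain, we find that the two points are $R$-equivalent over $F'$. Thus $\alpha = \beta$. As $\kappa^\times$ is infinite, so is $X_f(L)/R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmintro:main}]
We need $N+r+1$ variables. In case (1), use split systems with $n_1 = \cdots = n_{2d} = 6$ and $n_0 = N+3-12d$; then $n_0 = 6$ or $n_0 \geq 8$. In case (2), use augmented systems with $n_1 = \cdots = n_{3d} = 10$ and $n_0 = N+7-33d$; then $I = 3d-3$ and $n_0 \geq 6d+7 \geq 2I+4$. In either case the numerical hypotheses of Theorem~\ref{thm:stable} and of Section~\ref{ss:special} hold.

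If $k$ has characteristic $p > 0$, choose $\pi \in k$ transcendental over $\FF_p$, and let $\oo \subset k$ be the henselization of $\overline{\FF}_p[\pi]_{(\pi)}$. If $k$ has characteristic $0$, apply Lemma~\ref{lem:quadrics} over $\Q$, with integral quadrics. Choose a prime $p \nmid d$ such that the conclusions of that lemma persist modulo $p$. Let $\oo \subset k$ be a strict henselization of $\Z_{(p)}$, with $\pi = p$. By Lemma~\ref{lem:coefficients}, we may then take $f^\circ$ to have integer coefficients.

The systems of the chosen type that are congruent to $f^\circ$ modulo $\pi^{2r-1}$ are Zariski dense among all systems of that type over $k$. In characteristic $0$, this is already true of those with integer coefficients. So one of them, say $f$, lies in the dense open set of Theorem~\ref{thm:stable}. Then $X_f$ is a smooth complete intersection of dimension $N$ that has universally trivial $CH_0$ and is stably $\aone$-connected. By Theorem~\ref{thm:unstable}, $X_f(L)/R$ is infinite for some $L/k$. By Theorem~\ref{thm:recall}(2), $X_f$ is neither $\aone$-connected nor retract rational.
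\end{proof}

\begin{rem}
\label{rem:verygeneral}
Over $\cplx$, with the block sizes just used, the conclusion holds for every system of the given type whose coefficients are algebraically independent over $\Q$. To see this, take $\oo = W(\overline{\FF}_p)$ and embed it in $\cplx$. Since $\oo$ is uncountable, the congruence class of $f^\circ$ contains a system with algebraically independent coefficients that lies in the open set of Theorem~\ref{thm:stable}. Any two systems with algebraically independent coefficients are conjugate under an automorphism of $\cplx$. This justifies the example in $\PP^{65}$ given in the introduction.
\end{rem}

\begin{rem}
The proofs suggest why Theorems~\ref{thm:stable}(1) and \ref{thm:unstable} are compatible. Step 1 of Proposition~\ref{prop:trap} fails after adjoining a $d$-th root of $-a_1/a_2$ to $K$. The quadratic form in Step 2 becomes isotropic over a quadratic extension. Rational equivalences found over extensions of coprime degrees can be pushed forward and combined. There is no such operation for chains of rational curves.
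\end{rem}

\begin{rem}
\label{rem:open}
The argument needs $A$ and $G$ to vanish separately, so it does not apply to hypersurfaces. We do not know whether a smooth hypersurface over $\cplx$ with universally trivial $CH_0$ must be $\aone$-connected. Theorem~\ref{thmintro:stable} with $r = 1$ provides many test cases. The argument also needs a nontrivial valuation on $k$, so it says nothing over $\overline{\FF}_p$. Finally, since the obstruction is $R$-equivalence itself, it cannot decide whether $\aone$-connected smooth projective varieties are retract rational.
\end{rem}

\end{document}
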